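\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Infinitely many sign-changing solutions in dimension six]{Infinitely many sign-changing solutions of the Brezis-Nirenberg problem in arbitrary domains in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brezis-Nirenberg problem has infinitely many sign-changing solutions in every smooth bounded domain $\Omega\subset\R^6$, for every $0<\lambda\le\frac23\lambda_2(\Omega)$. No symmetry or genericity is assumed. The main step holds for all $\lambda>0$: a nondegenerate solution, or an isolated least energy solution, whose maximum exceeds $\lambda/2$ is the $L^2$-limit of infinitely many other solutions of the same equation.
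\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number of solutions of the problem
\begin{equation}\label{BN}
\begin{cases}
-\Delta u=\lambda u+|u|^{2^*-2}u&\hbox{in }\Omega,\\
u=0&\hbox{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain, $2^*=\frac{2N}{N-2}$ and $\lambda>0$ is fixed. We write $\lambda_1<\lambda_2\le\cdots$ for the Dirichlet eigenvalues of $-\Delta$ in $\Omega$.

Our goal is to show that for $N=6$ there are infinitely many sign-changing solutions, whatever the domain, for every $\lambda$ in an explicit range that contains all small values.

We first describe what is known. Brezis and Nirenberg \cite{BN} found a positive solution for $N\ge4$ and $0<\lambda<\lambda_1$. For $N\ge7$, Devillanova and Solimini \cite{DS1} proved that there are infinitely many solutions for every $\lambda>0$, and Schechter and Zou \cite{SZ} showed that infinitely many of them change sign. Both proofs rely on a compactness theorem for subcritical approximations, which fails in lower dimensions.

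For $N=4,5,6$, the results of \cite{DS2,CW} give only finitely many pairs of solutions in a general domain, their number depending on $N$. Infinitely many solutions have been obtained with the help of symmetry, by Fortunato and Jannelli \cite{FJ} for $N\ge4$ and by Sun, Wei and Yang \cite{SWY} in the ball of $\R^3$. Whether a general domain carries infinitely many sign-changing solutions when $N\le6$ is Open Question 4 in \cite{LVWW}.

For small $\lambda$, the sign-changing solutions that are typical of high dimensions are absent when $N\le 6$. There are no radial ones in a ball \cite{ABP}, and for $N=4,5,6$ there are no towers of two bubbles in any domain \cite{IP2}.

Dimension six has a further feature, which is our starting point. Building on \cite{ABP}, Iacopetti and Pacella \cite{IP1} studied the radial solutions with two nodal regions in the ball of $\R^6$. They showed that these solutions split into a bubble and a solution of the opposite sign as $\lambda$ tends to a value $\lambda_0$. This value is the only one at which the maximum of the positive solution equals $\lambda/2$; see also \cite{AGGPV}. Pistoia and Vaira \cite{PV} and Li, Vaira, Wei and Wu \cite{LVWW} constructed analogous solutions in generic domains. Their bubbles sit at critical points where a given solution takes the value $\pm\lambda/2$, and $\lambda$ has to be close to a special value.

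Here $\lambda$ stays fixed, and we use the whole region where a given solution is larger than $\lambda/2$. For $N=6$ and an arbitrary $\Omega$ we prove the following.
\begin{itemize}
\item[\textbf{(i)}] Let $\lambda>0$ and let $u_0$ be a solution with $\max u_0>\lambda/2$. Assume that $u_0$ is nondegenerate, or that it is an isolated least energy solution or least energy nodal solution. Then there are sign-changing solutions $u_k$, with the same $\lambda$, such that $u_k\to u_0$ in $L^2(\Omega)$ and $\min u_k\to-\infty$. If $\lambda/2$ is a regular value of $u_0$, their energies tend to infinity (Theorem \ref{teo1}).
\item[\textbf{(ii)}] If $0<\lambda\le\frac23\lambda_2$, then \eqref{BN} has infinitely many sign-changing solutions. The same holds whenever no eigenvalue $\lambda_i$ with $i\ge2$ lies in $(\lambda,\frac32\lambda)$ (Theorem \ref{teo2}).
\end{itemize}

Statement (ii) answers the question of \cite{LVWW} in dimension six for these values of $\lambda$. We do not settle it for all $\lambda>0$. For the remaining values, what is missing is one solution to which (i) applies.

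The idea is the following. A negative bubble placed on $u_0$ lowers the energy by shrinking where $u_0>\lambda/2$, and by expanding where $u_0<\lambda/2$. It also expands if its neighbours are too close. We put $k$ bubbles on a line and let the line sweep the region $\{u_0>\lambda/2\}$. The energy of this family exceeds that of $u_0$ and $k$ free bubbles by at most $Ck^{-3}$. The family links with a set of configurations on concentric spheres, on which the excess is positive. The resulting small positive level gives a new solution. Some of the $k$ bubbles may disappear in the process, but not all of them, and we never need to find their positions.

Several ingredients have earlier sources. The number of bubbles serves as a large parameter in the work of Bahri and Coron \cite{BC} and of Wei and Yan \cite{WY}. Many small negative bubbles on a positive solution appear, with symmetry, in the crown solutions of del Pino, Musso, Pacard and Pistoia \cite{DMPP}. The reduction in weighted uniform norms follows the scheme of \cite{DFM}, and the terms of our expansion that involve a single bubble have the form found in \cite{PV}. The two linked sets are classical dual cycles in configuration spaces \cite{FN,FH}.

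Section 2 collects facts about the solution $u_0$. Section 3 contains a reduction whose constants do not depend on the number of bubbles. The reduced energy is studied in Section 4, and the two theorems are proved in Section 5.

\section{Some preliminary results}

From now on $N=6$. We put $f(s)=\lambda s+|s|s$, so that $f'(s)=\lambda+2|s|$, and
\[
J(u)=\int_\Omega\Big(\frac12|\nabla u|^2-\frac\lambda2u^2-\frac13|u|^3\Big).
\]
This functional is of class $C^2$ on $H^1_0(\Omega)$, and its critical points are the classical solutions of \eqref{BN}. Let $E$ be the span of the eigenfunctions with eigenvalue at most $\lambda$, so that $E=\{0\}$ if $\lambda<\lambda_1$. Define
\begin{align*}
\mathcal N&=\{u\ne0:\ \langle J'(u),u\rangle=0,\ \langle J'(u),e\rangle=0\ \hbox{for all }e\in E\},\\
\mathcal M&=\{u:\ u^\pm\ne0,\ \langle J'(u),u^\pm\rangle=0\}.
\end{align*}

\begin{lem}\label{exist}
\begin{itemize}
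\item[(a)] For every $\lambda>0$, $\inf_{\mathcal N}J$ is attained by a solution of \eqref{BN}, called a least energy solution.
\item[(b)] For $0<\lambda<\lambda_1$, $\inf_{\mathcal M}J$ is attained by a solution of \eqref{BN}, called a least energy nodal solution.
\end{itemize}
\end{lem}
\begin{proof}
For (a) see \cite{BN} if $\lambda<\lambda_1$ and \cite{SWW} if $\lambda\ge\lambda_1$. For (b) see \cite{CSS}, and also \cite{TYZ}.
\end{proof}

\begin{lem}\label{height}
If no $\lambda_i$ with $i\ge2$ lies in $(\lambda,\frac32\lambda)$, then every sign-changing solution $u$ satisfies $\|u\|_\infty>\lambda/2$.
\end{lem}
\begin{proof}
Since $u$ changes sign, $0$ is the $i$-th Dirichlet eigenvalue of $-\Delta-\lambda-|u|$ for some $i\ge2$. The eigenvalues are strictly monotone with respect to the potential, and $|u|$ is not constant. Hence $\lambda_i-\lambda-\|u\|_\infty<0<\lambda_i-\lambda$. The second inequality forces $\lambda_i\ge\frac32\lambda$, and the first then gives the claim.
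\end{proof}

Fix a solution $u_0$. Let $L=-\Delta-f'(u_0)$, let $\K$ be the kernel of $L$ in $H^1_0(\Omega)$ with the $L^2$ norm $|\cdot|$, and let $\Pi$ be the $L^2$ projection onto $\K$. For bounded $h$, let $Gh$ be the solution $\phi\in H^1_0(\Omega)$ of $L\phi=h-\Pi h$, $\Pi\phi=0$. Then
\begin{equation}\label{green}
|Gh(z)|\le C\int_\Omega\frac{|h(y)|}{|z-y|^4}\,dy .
\end{equation}
Indeed, $G$ is symmetric and bounded on $L^\infty$, hence on $L^1$. Substitute the identity $\phi=(-\Delta)^{-1}(h-\Pi h+f'(u_0)\phi)$ into itself three times. The term that still contains $\phi$ has a bounded kernel, so it is at most $C\|h\|_{L^1}$. The other terms are bounded by the right-hand side of \eqref{green}.

We apply the implicit function theorem in $W^{2,p}\cap H^1_0$, $p>6$. For small $\xi\in\K$ it gives a unique $v_\xi$ near $u_0$ such that
\[
-\Delta v_\xi-f(v_\xi)=\kappa_\xi\in\K,\qquad \Pi(v_\xi-u_0)=\xi .
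\]
By Schauder estimates, $v_\xi$ is bounded in $C^{2,1/2}(\overline\Omega)$ and tends to $u_0$ in $C^2(\overline\Omega)$ as $\xi\to0$. The function $g(\xi)=J(v_\xi)-J(u_0)$ satisfies $\nabla g(\xi)=\kappa_\xi=o(|\xi|)$.

We say that $u_0$ is \emph{of minimum type} if $g(\xi)>0$ and $\nabla g(\xi)\ne0$ for all small $\xi\ne0$. A nondegenerate solution is of minimum type, since then $\K=\{0\}$.

\begin{lem}\label{mintype}
Let $u_0$ be one of the minimizers in Lemma \ref{exist}. Then either $u_0$ is of minimum type, or it is the limit in $C^2(\overline\Omega)$ of solutions different from $u_0$.
\end{lem}
\begin{proof}
We first find a finite dimensional space $H$ with two properties. The form $J''(u_0)$ is negative definite on $H$. Moreover, given a small $\rho>0$, for every $w$ close enough to $u_0$ in $H^1_0$ there is $y\in H$ with $\|y\|\le\rho$ such that $w+y$ lies in the constraint, $\mathcal N$ or $\mathcal M$.

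In case (a) take $H=\R u_0+E$. For $y=tu_0+e$ we have
\[
J''(u_0)[y,y]=\int_\Omega(|\nabla e|^2-\lambda e^2)-\int_\Omega|u_0|(y^2+e^2).
\]
This is negative unless $t=0$ and $e=0$, because $e$ is analytic. The second property follows from the implicit function theorem. Indeed, the differential along $H$ at $u_0$ of the equations defining $\mathcal N$ is $J''(u_0)|_{H\times H}$.

In case (b) take $H=\{su_0^+-tu_0^-:s,t\in\R\}$, on which $J''(u_0)$ equals $-s^2\int(u_0^+)^3-t^2\int(u_0^-)^3$. For $u=u_0+su_0^+-tu_0^-$, the quantities $\int(|\nabla u^\pm|^2-\lambda(u^\pm)^2-(u^\pm)^3)$ have the signs of $-s$ and $-t$. The second property follows from Miranda's theorem.

By these two properties and Taylor's formula, for $w$ near $u_0$,
\[
J(u_0)\le J(w+y)\le J(w)+\|J'(w)\|\,\|y\|-c\|y\|^2\le J(w)+C\|J'(w)\|^2 .
\]
Taking $w=v_\xi$ gives $g\ge-C|\nabla g|^2$ near $0$. So $\psi=\sqrt{\max(-g,0)}$ satisfies $|\nabla\psi|\ge c_0>0$ where $\psi>0$, while $\psi(\xi)=o(|\xi|)$.

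Suppose that $\psi(\xi_n)>0$ with $\xi_n\to0$. For large $n$ the function $\psi(\xi)-\frac{c_0}2|\xi-\xi_n|$ is negative on the sphere $|\xi-\xi_n|=|\xi_n|$. It therefore has a positive maximum inside, at which $|\nabla\psi|\le c_0/2$. This is impossible, so $g\ge0$ near $0$.

Finally, the zeros of $\nabla g$ give solutions $v_\xi$. If they do not accumulate at $0$, then $g$ cannot vanish at a small $\xi\ne0$, and $u_0$ is of minimum type.
\end{proof}

We cannot assume that $\lambda/2$ is a regular value of $u_0$. The next lemma controls the set
\[
\Sigma=\{z\in\Omega:\ u_0(z)=\lambda/2,\ \nabla u_0(z)=0\}.
\]

\begin{lem}\label{well}
Let $\max u_0>\lambda/2$. There is an open set $\Oo$ with $\{u_0>\lambda/2\}\subset\Oo\Subset\{u_0>\lambda/4\}$ such that:
\begin{itemize}
\item[(a)] $u_0<\lambda/2$ on $\partial\Oo$;
\item[(b)] every probability measure $\mu$ supported in $\Sigma\cap\overline\Oo$ satisfies $\iint|x-y|^{-4}d\mu(x)\,d\mu(y)=\infty$.
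\end{itemize}
\end{lem}
\begin{proof}
Where it is positive, $u_0$ is real analytic and $\Delta u_0<0$. So each $p\in\Sigma$ is the center of a small cylinder, with coordinates $(y,t)\in\R^5\times\R$, in which $\partial_{tt}u_0<0$ and $\{\partial_tu_0=0\}$ is an analytic graph $t=t(y)$ over a ball. Put $h(y)=u_0(y,t(y))-\lambda/2$. Inside the cylinder, $\Sigma$ lies in the part of the graph where $h=0$.

Let $\Sigma'$ be the set of points of $\Sigma$ near which $\{u_0\ge\lambda/2\}$ is a smooth hypersurface contained in $\Sigma$. If $h\equiv0$, then $p\in\Sigma'$. If $h\not\equiv0$, then by analyticity the cylinder contains no point of $\Sigma'$. Hence $\Sigma'$ is both open and closed in the compact set $\{u_0\ge\lambda/2\}$.

Let $\Oo$ be a small neighbourhood of $\{u_0\ge\lambda/2\}\setminus\Sigma'$ whose closure misses $\Sigma'$. Then (a) holds, and $h\not\equiv0$ at every $p\in\Sigma\cap\overline\Oo$. The zeros of a nontrivial analytic function $h$ lie in the countable union of the hypersurfaces $\{\partial^\nu h=0,\ \nabla\partial^\nu h\ne0\}$. Thus $\Sigma\cap\overline\Oo$ has $\sigma$-finite $4$-dimensional Hausdorff measure. Sets of finite $4$-dimensional measure have zero capacity for the kernel $|x-y|^{-4}$ (\cite{Ma}, Theorem 8.7), and (b) follows.
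\end{proof}

The positive solutions of $-\Delta U=U^2$ in $\R^6$ are the bubbles
\[
U_{m,x}(z)=\frac{24\,m}{(m+|z-x|^2)^2},\qquad m>0,\ x\in\R^6 .
\]
The usual concentration parameter is $\sqrt m$. We call $m$ the mass of the bubble, because
\[
\int_{\R^6}U_{m,x}^2=\alpha m,\qquad\alpha=96\pi^3 .
\]
The energy of a bubble is $S^3/6$, where $S$ is the Sobolev constant. Put $U=U_{1,0}$, and let $Z_0,Z_1,\dots,Z_6$ be the derivatives of $U_{m,x}$ with respect to $m,x^1,\dots,x^6$ at $(1,0)$.

\begin{lem}\label{nondeg}
The solutions of $-\Delta\phi=2U\phi$ in $\mathcal D^{1,2}(\R^6)$ are the linear combinations of $Z_0,\dots,Z_6$.
\end{lem}
\begin{proof}
See \cite{Rey} or \cite{BE}.
\end{proof}

\section{Finite dimensional reduction with any number of bubbles}

In this section and the next, $u_0$ is a solution of minimum type with $\max u_0>\lambda/2$, and $\Lambda=\|u_0\|_\infty$. We fix $\Oo$ as in Lemma \ref{well} and an open set $\Oo'$ with $\Oo\Subset\Oo'\Subset\{u_0>\lambda/4\}$. We also fix $\chi\in C_c^\infty(\{u_0>\lambda/4\})$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{\Oo'}$.

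Choose a closed ball $\overline B(x_*,\rho)\subset\Oo$ and numbers $\sigma\in(0,\lambda/8)$ and $r>0$ such that, for $|\xi|\le r$,
\begin{equation}\label{sigma}
\|v_\xi-u_0\|_\infty\le\sigma,\qquad v_\xi\le\frac\lambda2-\sigma\ \hbox{ on }\partial\Oo,\qquad v_\xi\ge\frac\lambda2+\sigma\ \hbox{ on }\overline B(x_*,\rho).
\end{equation}
We take $r$ so small that $g>0$ and $\nabla g\ne0$ for $0<|\xi|\le r$. It will be decreased once more in Lemma \ref{linear}. We write $v=v_\xi$, and note that $v\ge\lambda/8$ on the support of $\chi$.

Given masses $m_1,\dots,m_k>0$ and distinct points $x_1,\dots,x_k$, put
\[
d_{ij}=|x_i-x_j|,\qquad M=\sum_im_i,\qquad q_i=\sum_{j\ne i}\frac{24\,m_j}{d_{ij}^4}.
\]
The number $q_i$ measures the height of the other bubbles at $x_i$. We call $(\xi,m,x)$ \emph{admissible} if
\[
|\xi|\le r,\qquad M<\theta_0,\qquad x_i\in\Oo'\ \hbox{ and }\ q_i<2\Lambda\ \hbox{ for all }i,
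\]
where $\theta_0$ is a small constant. All constants below, including $\theta_0$, are independent of $k$ and of the admissible point, unless we say otherwise. In Sections 3 and 4, $o(1)$ denotes a quantity that tends to zero as $M\to0$, with the same uniformity.

Set $U_i=U_{m_i,x_i}$ and
\[
V=\sum_iU_i,\qquad V_i=V-U_i,\qquad\omega_i(z)=\frac{m_i}{m_i+|z-x_i|^2},\qquad\omega=\sum_i\omega_i .
\]
The \emph{cell} of $x_i$ is the set of points for which $x_i$ is a nearest center.

\begin{lem}\label{basic}
At an admissible point the following hold.
\begin{itemize}
\item[(a)] $m_i\le Cd_{ij}^4$ for $j\ne i$. In the cell of $x_i$ we have $V_i\le C$ and $\omega\le\omega_i+C\sqrt M$.
\item[(b)] $\sum_{j\ne l}U_jU_l\le CV$.
\item[(c)] In $\Omega$ we have $\omega\le C$, $M\le C\omega$, $\omega_j\le CU_j$ and $\omega^2\le MV$.
\item[(d)] $\int_\Omega(V+V^2)\le CM$ and $\int_\Omega V(y)|z-y|^{-4}dy\le C\omega(z)$.
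\end{itemize}
\end{lem}
\begin{proof}
The first bound in (a) follows from $q_j<2\Lambda$. In the cell of $x_i$ we have $|z-x_j|\ge d_{ij}/2$, so $V_i\le16q_i$. The Cauchy-Schwarz inequality gives $\omega^2\le MV$ and $(\omega-\omega_i)^2\le MV_i$. This proves (a), and (c) follows since $\Omega$ is bounded.

For (b), note that $\sum_{j\ne l}U_jU_l\le V^2-U_i^2\le2V_iV$, and use (a) in each cell. Part (d) follows from (b), from $\int_\Omega(U_j+U_j^2)\le Cm_j$, and from the rescaled form of the inequality $\int_{\R^6}U(y)|z-y|^{-4}dy\le C(1+|z|^2)^{-1}$.
\end{proof}

By (a), the balls $B(x_i,cm_i^{1/4})$ lie in the corresponding cells and in $\{\chi=1\}$, for some $c>0$. For small $\theta_0$ they contain the balls $B(x_i,\sqrt{m_i})$.

Fix a nonzero radial function $\eta\in C^\infty_c(B(0,1))$ with $\eta\ge0$. For $0\le l\le6$ put
\[
Y_l=\eta Z_l,\qquad Y_{il}(z)=\frac1{m_i}Y_l\Big(\frac{z-x_i}{\sqrt{m_i}}\Big).
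\]
Then $\int Y_lZ_n=a_l\delta_{ln}$ with $a_l>0$. Also $|Y_{il}|\le CU_i$ and $\int|Y_{il}|\le Cm_i^2$. We use the norms
\[
\|\phi\|_\omega=\sup_\Omega\frac{|\phi|}\omega,\qquad\|h\|_V=\sup_\Omega\frac{|h|}V,\qquad|c|=\max_{i,l}|c_{il}| .
\]

\begin{lem}\label{linear}
Let $r$ and $\theta_0$ be small. For all $h\in L^\infty(\Omega)$, $\zeta\in\K$ and $y=(y_{il})$, there is a unique $(\phi,\kappa,c)\in H^1_0(\Omega)\times\K\times\R^{7k}$ such that
\[
-\Delta\phi-f'(v-\chi V)\phi=h+\kappa+\sum_{i,l}c_{il}Y_{il},\qquad\Pi\phi=\zeta,\qquad\int_\Omega Y_{il}\phi=m_i^2y_{il}.
\]
Moreover,
\[
\|\phi\|_\omega+\frac{|\kappa|}M+|c|\le C\Big(\|h\|_V+\frac{|\zeta|}M+|y|\Big).
\]
\end{lem}
\begin{proof}
The problem is Fredholm of index zero, so it is enough to prove the estimate. Write the equation as $L\phi=\tilde h+\kappa$. Since $|f'(v-\chi V)-f'(u_0)|\le2V+2\|v-u_0\|_\infty$ and $\omega\le CV$, we have
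\[
\|\tilde h\|_V\le C\big(\|h\|_V+|c|+\|\phi\|_\infty+\|v-u_0\|_\infty\|\phi\|_\omega\big).
\]
Now $\kappa=-\Pi\tilde h$ and $\phi=G\tilde h+\zeta$. By \eqref{green} and Lemma \ref{basic}, for small $r$,
\begin{equation}\label{lin1}
\|\phi\|_\omega+\frac{|\kappa|}M\le C\Big(\|h\|_V+\frac{|\zeta|}M+|c|+\|\phi\|_\infty\Big).
\end{equation}

Suppose that the estimate fails. Then there is a sequence, with $k$ allowed to vary, along which
\[
M\to0,\qquad\|h\|_V+\frac{|\zeta|}M+|y|\to0,\qquad\|\phi\|_\omega+|c|=1 .
\]
By \eqref{lin1}, $|c|+\|\phi\|_\infty\ge2c_0>0$. So for some $i$ either $\max_l|c_{il}|\ge c_0$, or $|\phi(z)|\ge c_0$ at a point $z$ in the cell of $x_i$. In the second case Lemma \ref{basic}(a) gives $|z-x_i|\le C\sqrt{m_i}$.

On the expanding balls $|w|\le cm_i^{-1/4}$, the functions $\phi(x_i+\sqrt{m_i}\,w)$ are bounded by $(1+|w|^2)^{-1}+C\sqrt M$. By elliptic estimates a subsequence converges locally uniformly to some $\phi_\infty$, with $c_{il}\to c_l$ and
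\[
-\Delta\phi_\infty-2U\phi_\infty=\sum_lc_lY_l,\qquad|\phi_\infty|\le\frac1{1+|w|^2},\qquad\int_{\R^6}Y_l\phi_\infty=0 .
\]
By the choice of $i$, $\phi_\infty$ and the $c_l$ are not all zero. On the other hand, $\phi_\infty$ is the Newtonian potential of a function in $L^{3/2}$, so it belongs to $\mathcal D^{1,2}(\R^6)$. Testing with $Z_l$ gives $c_l=0$. Lemma \ref{nondeg} and the orthogonality conditions then give $\phi_\infty=0$, a contradiction.
\end{proof}

\begin{prop}\label{reduction}
Let $\theta_0$ be small. There is $C_1$ such that, at every admissible point, the problem
\begin{equation}\label{proj}
-\Delta u-f(u)=\kappa+\sum_{i,l}c_{il}Y_{il},\qquad\Pi(u-u_0)=\xi,\qquad\int_\Omega Y_{il}(u+U_i)=0
\end{equation}
has a unique solution $(u,\kappa,c)\in H^1_0(\Omega)\times\K\times\R^{7k}$ of the form
\[
u=v-\chi V+\phi,\qquad\|\phi\|_\omega\le C_1 .
\]
It is of class $C^1$ in $(\xi,m,x)$, and
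\begin{equation}\label{bounds}
|c|\le C,\qquad|\kappa-\kappa_\xi|\le CM,\qquad\int_\Omega|\nabla\phi|^2\le CM .
\end{equation}
\end{prop}
\begin{proof}
The equation for $\phi$ is
\begin{equation}\label{eqphi}
-\Delta\phi-f'(v-\chi V)\phi=R+N(\phi)+\kappa-\kappa_\xi+\sum_{i,l}c_{il}Y_{il},
\end{equation}
where
\begin{align*}
R&=-\Delta(\chi V)+f(v-\chi V)-f(v),\\
N(\phi)&=f(v-\chi V+\phi)-f(v-\chi V)-f'(v-\chi V)\phi .
\end{align*}
Near $\overline{\Oo'}$, where $\chi=1$ and $v>0$, the identity $|s|s=2s_+^2-s^2$ gives
\begin{equation}\label{R}
-R=\sum_{j\ne l}U_jU_l+(\lambda-2v)V+2\big(v^2-(v-V)_+^2\big).
\end{equation}
In the rest of $\Omega$ we have $|R|\le CM$. Hence $\|R\|_V\le C$ by Lemma \ref{basic}.

The constraints read $\Pi\phi=\Pi(\chi V)=O(M)$ and $\int Y_{il}\phi=\int Y_{il}(V_i-v)=O(m_i^2)$. Since $f'$ is Lipschitz and $\omega^2\le MV$, we also have
\[
\|N(\phi_1)-N(\phi_2)\|_V\le2M\max(\|\phi_1\|_\omega,\|\phi_2\|_\omega)\,\|\phi_1-\phi_2\|_\omega .
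\]
Lemma \ref{linear} and the contraction principle now give a unique solution with $\|\phi\|_\omega\le C_1$, provided $C_1$ is large and $\theta_0$ is small. In fact $\|\phi\|_\omega\le C_1/2$. They also give the first two bounds in \eqref{bounds}. By \eqref{eqphi} we have $|\Delta\phi|\le CV$, and the third bound follows.

The linearization of \eqref{proj} at this solution is the problem of Lemma \ref{linear}, perturbed by a term of $\|\cdot\|_V$-norm at most $CM\|\cdot\|_\omega$. It is therefore invertible, and the implicit function theorem in $W^{2,p}\cap H^1_0$ gives the $C^1$ dependence.
\end{proof}

With $u$ as in Proposition \ref{reduction}, the reduced energy is
\[
\Phi(\xi,m,x)=J(u)-J(u_0)-\frac k6S^3 .
\]

\begin{lem}\label{mult}
We have $\nabla_\xi\Phi=\kappa$. With $|c_i|=\max_l|c_{il}|$ and $1\le n\le6$,
\[
\partial_{m_i}\Phi=-a_0c_{i0}+O(m_i|c_i|),\qquad m_i^{-1/2}\partial_{x_i^n}\Phi=-a_nc_{in}+O(m_i|c_i|).
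\]
In particular, for small $\theta_0$, the derivatives of $\Phi$ in $m_i$ and $x_i$ all vanish if and only if $c_i=0$.
\end{lem}
\begin{proof}
For any derivative $\partial$ in the parameters, $\partial\Phi=\int(\kappa+\sum c_{jl}Y_{jl})\,\partial u$. We differentiate the constraints in \eqref{proj}. For a derivative in $\xi$ this gives the first claim at once. For a derivative in $m_i$ or $x_i$ it gives
\[
\partial\Phi=-\sum_lc_{il}\int_\Omega\big(Y_{il}\,\partial U_i+(u+U_i)\,\partial Y_{il}\big).
\]
The first integral is computed by scaling. For the second we use that $u+U_i=v-V_i+\phi$ is bounded on $B(x_i,\sqrt{m_i})$.
\end{proof}

\section{Asymptotic analysis of the reduced energy}

Put $b_i=v(x_i)-\lambda/2$. The next result estimates the derivatives of $\Phi$ for each bubble separately, however small its mass is compared with the others.

\begin{prop}\label{grad}
There is a constant $\beta>0$ such that, at admissible points,
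\begin{align}
\partial_{m_i}\Phi&=\alpha\big(b_i-q_i-\beta v(x_i)^{3/2}m_i^{1/2}\big)+o(1)\big(q_i+m_i^{1/2}\big)+O\big(\sqrt{Mq_i}\big),\label{dm}\\
\frac1{m_i}\nabla_{x_i}\Phi&=\alpha\big(\nabla v(x_i)-\nabla_{x_i}q_i\big)+o(1).\label{dx}
\end{align}
\end{prop}
\begin{proof}
Let $T$ be either $\partial_{m_i}U_i$, in which case we set $s=0$, or $m_i^{-1}\partial_{x_i^n}U_i$, in which case we set $s=1$. Then
\[
-\Delta T=2U_iT,\qquad|T|\le C(m_i+|z-x_i|^2)^{-(4+s)/2}.
\]
We call a quantity \emph{negligible} if it is of the size of the error in \eqref{dm} when $s=0$, or in \eqref{dx} when $s=1$. Note that $O(M)$ is negligible. Indeed $M-m_i\le Cq_i$, so $M\le m_i+C\sqrt{Mq_i}$.

\medskip\noindent\textbf{Step 1:} \emph{the integral $\int_\Omega(\omega_i+V_i)|T|$ is negligible.}

The integral of $\omega_i|T|$ is $O(m_i|\log m_i|)$ if $s=0$ and $O(m_i^{1/2})$ if $s=1$. Moreover
\[
\int_\Omega V_i|T|\le C\sum_{j\ne i}m_j\int_{\R^6}\frac{dz}{|z-x_j|^4|z-x_i|^{4+s}}\le C\sum_{j\ne i}\frac{m_j}{d_{ij}^{2+s}} .
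\]
By H\"older's inequality the last sum is $O(\sqrt{Mq_i})$ if $s=0$ and $O(M^{1/4})$ if $s=1$.

\medskip\noindent\textbf{Step 2:} \emph{up to negligible terms, the left-hand sides of \eqref{dm} and \eqref{dx} equal $-(I_1+I_2+I_3)$, where}
\[
I_1=2\int\chi\,U_iV_iT,\qquad I_2=\int\chi(\lambda-2v)U_iT,\qquad I_3=2\int\chi\big(v^2-(v-U_i)_+^2\big)T .
\]

Multiply \eqref{eqphi} by $\chi T$ and integrate. Since $\phi=O(M)$ on the support of $\nabla\chi$, integration by parts gives $\int(-\Delta\phi-2U_i\phi)\chi T=O(M)$. By Lemma \ref{basic} and \eqref{bounds}, each of the functions
\[
\big(f'(v-\chi V)-2U_i\big)\phi,\qquad N(\phi),\qquad\kappa-\kappa_\xi,\qquad\sum_{j\ne i}\sum_lc_{jl}Y_{jl}
\]
is $O(\omega_i+V_i)$. Next apply Lemma \ref{basic}(b) to the bubbles other than $U_i$. Together with \eqref{R}, this shows that on the support of $\chi$
\[
-R=2U_iV_i+(\lambda-2v)U_i+2\big(v^2-(v-U_i)_+^2\big)+O(\omega_i+V_i).
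\]
By Step 1, $\sum_lc_{il}\int Y_{il}T=I_1+I_2+I_3$ up to negligible terms. This sum equals $a_0c_{i0}$ if $s=0$ and $m_i^{-1/2}a_nc_{in}$ if $s=1$. Lemma \ref{mult} and the bound $|c|\le C$ complete the step.

\medskip\noindent\textbf{Step 3:} \emph{computation of $I_1$.}

Removing $\chi$ and integrating over $\R^6$ changes $I_1$ by $O(M)$. For $j\ne i$ we have $2\int U_iTU_j=\int(-\Delta T)U_j=\int TU_j^2$. Write $d=d_{ij}$ and expand $T$ to second order on $B(x_j,d/2)$. The linear term integrates to zero, and $|D^2T|\le Cd^{-6-s}$ there. The region outside this ball contributes $O(m_j^2d^{-6-s})$. Hence
\[
\int_{\R^6}TU_j^2=\alpha m_jT(x_j)+O\big(m_j^2|\log m_j|\,d^{-6-s}\big).
\]
Up to $O(m_id^{-6-s})$, the value $T(x_j)$ is $24d^{-4}$ if $s=0$ and $24\,\partial_{x_i^n}d^{-4}$ if $s=1$. Since $m_i,m_j\le Cd^4$, both errors contribute $o(1)\,m_jd^{-4}$. Summing over $j$, we find that up to negligible terms $I_1=\alpha q_i$ if $s=0$ and $I_1=\alpha\,\partial_{x_i^n}q_i$ if $s=1$.

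\medskip\noindent\textbf{Step 4:} \emph{computation of $I_2$ and $I_3$.}

Let $s=0$. We have $\int_{\R^6}U_iT=\alpha/2$, and $U_iT$ is radial about $x_i$. A Taylor expansion of $\chi(\lambda-2v)$ gives $I_2=-\alpha b_i+O(m_i|\log m_i|)$. In $I_3$ put $z=x_i+m_i^{1/4}w$ and $t=v(x_i)$. Dominated convergence gives
\[
m_i^{-1/2}I_3=2\int_{\R^6}\Big(t^2-\big(t-24|w|^{-4}\big)_+^2\Big)\frac{24}{|w|^4}\,dw+o(1).
\]
The integral is finite and positive, and it is homogeneous of degree $3/2$ in $t$. We define $\beta$ by writing the first term on the right as $\alpha\beta t^{3/2}$.

Let $s=1$. Integration by parts gives
\[
I_2=\frac1{2m_i}\int\partial_n\big(\chi(\lambda-2v)\big)U_i^2=-\alpha\,\partial_nv(x_i)+o(1).
\]
Finally $|I_3|\le C\int\min(1,U_i)|T|\le Cm_i^{1/4}$. Steps 2--4 prove the proposition.
\end{proof}

Define
\[
B=\sum_im_ib_i,\qquad W=\sum_im_iq_i,\qquad D=\beta\sum_iv(x_i)^{3/2}m_i^{3/2}.
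\]

\begin{lem}\label{energy}
At admissible points,
\begin{equation}\label{Phi}
\Phi=g(\xi)+\alpha\Big(B-\frac12W-\frac23D\Big)+o(1)(W+D)+O(M\sqrt W).
\end{equation}
In particular $|\Phi-g(\xi)|\le CM$. Moreover, for small $\theta_0$,
\begin{equation}\label{concave}
\Phi\ge g(\xi)+\sum_im_i\partial_{m_i}\Phi+\frac\alpha4(W+D)-CM^2 .
\end{equation}
\end{lem}
\begin{proof}
Since $\sum m_i\sqrt{Mq_i}\le M\sqrt W$, formula \eqref{dm} gives
\begin{equation}\label{ray}
\sum_im_i\partial_{m_i}\Phi=\alpha(B-W-D)+o(1)(W+D)+O(M\sqrt W).
\end{equation}
The points $(\xi,tm,x)$ with $0<t\le1$ are admissible. As $t\to0$, the bubbles concentrate at distinct fixed points and $\phi\to0$ in $H^1_0$ by \eqref{bounds}. Hence $\Phi(\xi,tm,x)\to g(\xi)$. Integrating \eqref{ray} along this ray gives \eqref{Phi}. Subtracting \eqref{ray} from \eqref{Phi} and using Young's inequality gives \eqref{concave}.
\end{proof}

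We also need a consequence of \eqref{dx}. Let $\Gamma(z)=|z|^{-4}$, and let $X$ be a fixed bounded Lipschitz vector field. If $\nabla_x\Phi=0$, we multiply \eqref{dx} by $m_iX(x_i)$, sum over $i$ and symmetrize to get
\begin{equation}\label{virial}
\sum_im_iX(x_i)\cdot\nabla v(x_i)=12\sum_{i\ne j}m_im_j\big(X(x_i)-X(x_j)\big)\cdot\nabla\Gamma(x_i-x_j)+o(M).
\end{equation}
The sum on the right is $O(W)$.

\begin{lem}\label{support}
Consider a sequence of admissible points, with $k$ allowed to vary, such that $x_i\in\overline\Oo$ for all $i$ and
\[
M\to0,\qquad\xi\to0,\qquad\nabla_x\Phi=0,\qquad W+\sum_im_i|\partial_{m_i}\Phi|=o(M).
\]
Then every weak limit of the probability measures $\mu=M^{-1}\sum_im_i\delta_{x_i}$ is supported in $\Sigma\cap\overline\Oo$.
\end{lem}
\begin{proof}
By \eqref{dm} we have $\sum m_i|b_i|=o(M)$. By \eqref{virial} with $X=\chi\nabla u_0$ we have $\sum m_i\nabla u_0(x_i)\cdot\nabla v(x_i)=o(M)$. Since $v\to u_0$ in $C^1$, it follows that $\int(|u_0-\lambda/2|+|\nabla u_0|^2)\,d\mu\to0$.
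\end{proof}

We can now show that, at the points relevant to the linking argument, a small value of $\Phi$ forces a small total mass.

\begin{prop}\label{tie}
There is $\theta_1>0$, independent of $k$, with the following property. At any admissible point where $M\le\theta_1$, $\nabla_x\Phi=0$, and $x_i\in\overline\Oo$ and $\partial_{m_i}\Phi\ge0$ for all $i$, we have
\[
\Phi>M^2 .
\]
\end{prop}
\begin{proof}
Otherwise there is a sequence of such points with $M\to0$ and $\Phi\le M^2$. By \eqref{concave},
\[
g(\xi)+\sum_im_i\partial_{m_i}\Phi+W+D\le CM^2,
\]
and all the terms on the left are nonnegative. Hence $\xi\to0$ and Lemma \ref{support} applies. A subsequence of the measures $\mu$ converges to a probability measure $\mu_\infty$ supported in $\Sigma\cap\overline\Oo$.

The bound on $D$ gives $\max_im_i\le CM^{4/3}$. So for every $A>0$,
\[
\iint\min\big(\Gamma(x-y),A\big)\,d\mu\,d\mu\le\frac W{24M^2}+A\,\frac{\max_im_i}M\le C+CAM^{1/3}.
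\]
We pass to the limit along the sequence and then let $A\to\infty$. This gives $\iint\Gamma(x-y)\,d\mu_\infty\,d\mu_\infty\le C$, which contradicts Lemma \ref{well}(b).
\end{proof}

\section{Existence of infinitely many sign-changing solutions}

We keep the notation of the last two sections. By \eqref{sigma}, \eqref{dm} and Lemma \ref{energy}, we can fix $0<\theta<\min(\theta_0,\theta_1)$ such that, at admissible points with $M\le\theta$,
\begin{gather}
\partial_{m_i}\Phi<0\quad\hbox{if }q_i=\Lambda\hbox{ or }x_i\in\partial\Oo,\label{exit}\\
\Phi\ge\theta^2\quad\hbox{if }|\xi|=r.\label{wall}
\end{gather}
Condition \eqref{wall} is void if $\K=\{0\}$. For $\eps>0$ define
\begin{align*}
\mathcal A&=\{(\xi,m,x):\ |\xi|\le r,\ M<\theta,\ x_i\in\Oo\hbox{ and }q_i<\Lambda\hbox{ for all }i\},\\
\mathcal X_\eps&=\{(\xi,m,x):\ |\xi|\le r,\ M\le\theta,\ x_i\in\overline\Oo,\ q_i\le\Lambda\hbox{ and }m_i\ge\eps\hbox{ for all }i\}.
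\end{align*}
On $\mathcal X_\eps$ we have $d_{ij}^4\ge24\eps/\Lambda$, so $\mathcal X_\eps$ is a compact set of admissible points. We call a point of $\mathcal X_\eps$ \emph{stationary} if
\[
\nabla_\xi\Phi=0,\qquad\nabla_x\Phi=0,\qquad\partial_{m_i}\Phi\ge0\ \hbox{ for all }i,\qquad\partial_{m_i}\Phi=0\ \hbox{ if }m_i>\eps .
\]

\begin{prop}\label{link}
There is a constant $C_*$ with the following property. For every large $k$ there is $\ell_k>0$ such that, for all sufficiently small $\eps>0$, the set $\mathcal X_\eps$ contains a stationary point with
\[
\ell_k\le\Phi\le C_*k^{-3}.
\]
\end{prop}
\begin{proof}
We divide the argument into four steps.

\medskip\noindent\textbf{Step 1:} \emph{bubbles on concentric spheres.}

Put $\rho_i=(i-1)\rho/k$. For $\tau>0$ define a map with values in $\R^{k+6}$ by
\[
\Psi(\xi,m,x)=\big(x_1-x_*,\ |x_2-x_1|-\rho_2,\ \dots,\ |x_k-x_1|-\rho_k,\ M-\tau\big).
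\]
Let $\mathcal Z$ be the set of its zeros with $|\xi|\le r$ and all $m_i>0$. On $\mathcal Z$ all the centers lie in $B(x_*,\rho)$, and $d_{ij}\ge\rho/k$. Hence
\[
B\ge\sigma\tau,\qquad q_i\le24\tau(k/\rho)^4,\qquad D\le C\tau^{3/2}.
\]
By \eqref{Phi} and $g\ge0$, we can fix $\tau$, depending on $k$, so small that
\begin{equation}\label{Z}
\mathcal Z\subset\mathcal A,\qquad\Phi\ge2\ell_k\ \hbox{ on }\mathcal Z,\qquad\hbox{where }\ell_k=\alpha\sigma\tau/4 .
\end{equation}

\medskip\noindent\textbf{Step 2:} \emph{bubbles on a line.}

Fix a unit vector $e$. For $y\in\R^6$, $0<t_2<\dots<t_k$ and $s>0$, let $\gamma(y,t,s)$ be the point with
\[
\xi=0,\qquad m_1=\dots=m_k=s,\qquad x_1=y,\qquad x_i=y+t_ie\quad(i\ge2).
\]
Let $Q$ be the set of $(y,t,s)$ such that $s>\eps$ and $\gamma(y,t,s)\in\mathcal A$. It is a bounded open subset of $\R^{k+6}$, and $\gamma$ maps $\overline Q$ continuously into $\mathcal X_\eps$.

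Among $k$ collinear points of $\Omega$, two are at distance at most $\operatorname{diam}\Omega/(k-1)$. The condition $q_i\le\Lambda$ then gives $s\le Ck^{-4}$, that is, $M\le Ck^{-3}$. By Lemma \ref{energy},
\begin{equation}\label{upper}
\Phi\circ\gamma\le C_*k^{-3}\quad\hbox{on }\overline Q .
\end{equation}
We take $k$ so large that $C_*k^{-3}<\theta^2$.

At a point of $\partial Q$, either $\gamma\notin\mathcal A$ or $s=\eps$. In the second case $\Phi\circ\gamma\le Ck\eps$. So for small $\eps$,
\begin{equation}\label{bdry}
\gamma(\partial Q)\cap\mathcal A\subset\{\Phi<\ell_k\}.
\end{equation}
Finally, $\Psi\circ\gamma(y,t,s)=(y-x_*,\,t_2-\rho_2,\dots,t_k-\rho_k,\,ks-\tau)$. Its only zero belongs to $Q$ if $k\eps<\tau$. Hence
\begin{equation}\label{degree}
\deg(\Psi\circ\gamma,Q,0)=1 .
\end{equation}

\medskip\noindent\textbf{Step 3:} \emph{a deformation.}

Suppose that the compact set $\mathcal C=\mathcal X_\eps\cap\{\ell_k\le\Phi\le C_*k^{-3}\}$ contains no stationary point. By \eqref{wall}, $|\xi|<r$ on $\mathcal C$. To each $p\in\mathcal C$ we assign a constant vector field $F_p$ with $d\Phi(p)F_p<0$, as follows.
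\begin{itemize}
\item[(1)] If $\partial_{m_i}\Phi(p)<0$ for some $i$, take $F_p=\partial_{m_i}$.
\item[(2)] If not, and $(\nabla_\xi\Phi,\nabla_x\Phi)(p)\ne0$, take $F_p=-(\nabla_\xi\Phi(p),0,\nabla_x\Phi(p))$.
\item[(3)] In the remaining case there is $i$ with $m_i>\eps$ and $\partial_{m_i}\Phi(p)>0$. Take $F_p=-\partial_{m_i}$.
\end{itemize}
In cases (2) and (3), \eqref{exit} shows that $q_j<\Lambda$ and $x_j\in\Oo$ for all $j$. In case (3), Proposition \ref{tie} gives $M^2<\Phi<\theta^2$, so that $M<\theta$.

Choose a neighbourhood of $p$ made of admissible points with $|\xi|<r$, in which $d\Phi\,F_p<0$. In cases (2) and (3) we also require $q_j<\Lambda$ and $x_j\in\Oo$ for all $j$ on this neighbourhood. In case (3) we require in addition $M<\theta$ and $m_i>\eps$. Cover $\mathcal C$ by finitely many of these neighbourhoods, and glue the fields $F_p$ with nonnegative cut-off functions. We obtain a smooth compactly supported field $F$ such that
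\[
d\Phi\,F\le0\ \hbox{ at all admissible points},\qquad d\Phi\,F\le-c_2<0\ \hbox{ on }\mathcal C .
\]
Let $\varphi^t$, $t\ge0$, be its flow. It preserves the condition $|\xi|\le r$. It also preserves $m_i\ge\eps$, since the $m_i$-component of $F$ is nonnegative where $m_i\le\eps$.

We claim that a trajectory never enters $\mathcal A$ from outside. Consider the set where $q_j\ge\Lambda$ or $x_j\notin\Oo$ for some $j$. There $F$ equals the sum of its terms of type (1). The flow of this sum fixes $x$ and does not decrease any mass, so it preserves the set. By uniqueness, so does $\varphi^t$. In the same way, on $\{M\ge\theta\}$ the field $F$ equals the sum of its terms of types (1) and (2), whose flow does not decrease $M$. This proves the claim.

\medskip\noindent\textbf{Step 4:} \emph{conclusion.}

By the claim and \eqref{bdry}, at all times each point of $\varphi^t\gamma(\partial Q)$ either lies outside $\mathcal A$ or satisfies $\Phi<\ell_k$. By \eqref{Z}, $\Psi\circ\varphi^t\circ\gamma$ has no zero on $\partial Q$. So its degree is $1$ for all $t$, by \eqref{degree}.

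Now let $t>C_*k^{-3}/c_2$. By \eqref{upper}, no trajectory starting in $\gamma(\overline Q)$ can stay in $\mathcal C$ up to time $t$. So every point of $\varphi^t\gamma(\overline Q)$ either lies outside $\mathcal A$ or satisfies $\Phi<\ell_k$. Then $\Psi\circ\varphi^t\circ\gamma$ has no zero at all, which is a contradiction.
\end{proof}

\begin{teo}\label{teo1}
Let $\Omega\subset\R^6$ be a smooth bounded domain and let $\lambda>0$. Let $u_0$ be a solution of \eqref{BN} of minimum type with $\max u_0>\lambda/2$. Then for every large $k$ there is a sign-changing solution $u_k$ of \eqref{BN} such that, as $k\to\infty$:
\begin{itemize}
\item[(i)] $u_k\to u_0$ in $L^2(\Omega)$ and $\min u_k\to-\infty$;
\item[(ii)] there are an integer $1\le n_k\le k$, centers $x_i\in\overline\Oo$ and masses $m_i>0$ with $\sum_im_i\le Ck^{-3/2}$, such that
\[
\Big\|u_k-u_0+\chi\sum_{i=1}^{n_k}U_{m_i,x_i}\Big\|_{H^1_0}\to0,\qquad J(u_k)-J(u_0)-\frac{n_k}6S^3\to0 ;
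\]
\item[(iii)] if $\lambda/2$ is a regular value of $u_0$, then $n_k\to\infty$, and so $J(u_k)\to\infty$.
\end{itemize}
\end{teo}
\begin{proof}
\textbf{Step 1:} \emph{the limit $\eps\to0$ for fixed $k$.}

Take the stationary points given by Proposition \ref{link}, and let $u^\eps$ be the corresponding solutions of \eqref{proj}. By Proposition \ref{tie} and Lemma \ref{energy},
\begin{equation}\label{small}
M\le C_*^{1/2}k^{-3/2},\qquad g(\xi)\le\Phi+CM\le Ck^{-3/2}.
\end{equation}
Along a sequence $\eps\to0$ the parameters $\xi$, $m_i$ and $x_i$ converge. Let $I$ be the set of indices whose mass has a positive limit.

The set $I$ is not empty. Otherwise $M\to0$. Since $\kappa=\nabla_\xi\Phi=0$, \eqref{bounds} gives $\nabla g(\xi)=\kappa_\xi\to0$, and so $\xi\to0$. Then $\Phi\le g(\xi)+CM\to0$, which contradicts $\Phi\ge\ell_k$.

For $i\in I$ and small $\eps$ we have $m_i>\eps$, so $c_i=0$ by Lemma \ref{mult}. For $i\notin I$ the coefficients $c_{il}$ are bounded and $Y_{il}\to0$ in $L^1$. Hence $-\Delta u^\eps-f(u^\eps)\to0$ in $L^1(\Omega)$. The functions $u^\eps$ are bounded in $H^1_0(\Omega)$. So a subsequence converges, weakly in $H^1_0$ and strongly in $L^2$, to a solution $u_k$ of \eqref{BN}.

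The $n_k=|I|$ remaining bubbles have distinct centers and form an admissible point, because the bounds $q_i\le\Lambda$ persist. From now on $\xi$, $V$, $\omega$, $M$, $W$ and $\Phi$ refer to this point. For $i\notin I$, the functions $U_i$ and $\omega_i$ tend to zero almost everywhere. Therefore
\[
u_k=v_\xi-\chi V+\phi,\qquad|\phi|\le C_1\omega .
\]
The constraints in \eqref{proj} for $\xi$ and for $i\in I$ also pass to the limit. By the uniqueness in Proposition \ref{reduction}, $u_k$ is the solution of \eqref{proj} at this point, with $\kappa=0$ and $c=0$. By Lemma \ref{mult}, all the derivatives of $\Phi$ vanish there.

\medskip\noindent\textbf{Step 2:} \emph{proof of (i) and (ii).}

By \eqref{small}, $M\le Ck^{-3/2}$ and $\xi\to0$ as $k\to\infty$. Now (ii) follows from \eqref{bounds} and the bound $|\Phi-g(\xi)|\le CM$. Lemma \ref{basic}(d) gives $u_k\to u_0$ in $L^2$. At any of the centers,
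\[
u_k(x_i)\le C-\frac{24}{m_i}\le C-\frac{24}M\to-\infty .
\]
Since $u_0^+\ne0$, the function $u_k$ changes sign for large $k$.

\medskip\noindent\textbf{Step 3:} \emph{proof of (iii).}

Suppose that $n_k$ is bounded along a subsequence. We may assume that the centers converge to finitely many points. Choose a smooth compactly supported field $X$ equal to $z-p$ near each of these points $p$.

The left-hand side of \eqref{virial} is then $o(M)$. Since $z\cdot\nabla\Gamma=-4\Gamma$, the right-hand side is $-2W+O(M^2)+o(M)$. Hence $W=o(M)$, and Lemma \ref{support} shows that $\Sigma$ is not empty. So $\lambda/2$ is a critical value of $u_0$.
\end{proof}

\begin{teo}\label{teo2}
Let $\Omega\subset\R^6$ be a smooth bounded domain. Let $\lambda>0$ be such that no eigenvalue $\lambda_i$ with $i\ge2$ lies in $(\lambda,\frac32\lambda)$. Then \eqref{BN} has infinitely many sign-changing solutions. In particular this holds for every
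\[
0<\lambda\le\frac23\lambda_2 .
\]
\end{teo}
\begin{proof}
If $\lambda<\lambda_1$, let $u_0$ be a least energy nodal solution. If $\lambda\ge\lambda_1$, let $u_0$ be a least energy solution; testing the equation with the first eigenfunction shows that it changes sign. In both cases Lemma \ref{height} gives $\|u_0\|_\infty>\lambda/2$. Replacing $u_0$ by $-u_0$ if necessary, we have $\max u_0>\lambda/2$.

We apply Lemma \ref{mintype}. If $u_0$ is the uniform limit of other solutions, then infinitely many of them change sign. Otherwise $u_0$ is of minimum type, and Theorem \ref{teo1} applies. The solutions $u_k$ then form an infinite set, because $\min u_k\to-\infty$.
\end{proof}

\begin{rem}
Let $\Omega$ be a ball and $0<\lambda<\lambda_1$. The positive solution $u_\lambda$ is radial, strictly decreasing and unique \cite{GNN,AY}, so it is of minimum type by Lemma \ref{mintype}. Whenever $u_\lambda(0)>\lambda/2$, Theorem \ref{teo1} shows that $u_\lambda$ is the $L^2$-limit of sign-changing solutions with unbounded energy. The borderline case $u_\lambda(0)=\lambda/2$ is the value $\lambda_0$ of \cite{IP1}.
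\end{rem}

\begin{rem}
Theorem \ref{teo1} puts no restriction on $\lambda$. So if \eqref{BN} had only finitely many solutions for some $\lambda>0$ and some $\Omega\subset\R^6$, all its nondegenerate solutions and all the minimizers in Lemma \ref{exist} would satisfy $\|u\|_\infty\le\lambda/2$. We have not excluded this when the spectral condition of Theorem \ref{teo2} fails, as it does for all large $\lambda$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AY} Adimurthi, S. L. Yadava, \emph{An elementary proof of the uniqueness of positive radial solutions of a quasilinear Dirichlet problem}, Arch. Rational Mech. Anal. 127 (1994), 219--229.

\bibitem{AGGPV} A. L. Amadori, F. Gladiali, M. Grossi, A. Pistoia, G. Vaira, \emph{A complete scenario on nodal radial solutions to the Brezis Nirenberg problem in low dimensions}, Nonlinearity 34 (2021), 8055--8093.

\bibitem{ABP} F. V. Atkinson, H. Brezis, L. A. Peletier, \emph{Nodal solutions of elliptic equations with critical Sobolev exponents}, J. Differential Equations 85 (1990), 151--170.

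\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BN} H. Brezis, L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983), 437--477.

\bibitem{CSS} G. Cerami, S. Solimini, M. Struwe, \emph{Some existence results for superlinear elliptic boundary value problems involving critical exponents}, J. Funct. Anal. 69 (1986), 289--306.

\bibitem{CW} M. Clapp, T. Weth, \emph{Multiple solutions for the Brezis-Nirenberg problem}, Adv. Differential Equations 10 (2005), 463--480.

\bibitem{DFM} M. del Pino, P. Felmer, M. Musso, \emph{Two-bubble solutions in the super-critical Bahri-Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003), 113--145.

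\bibitem{DMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011), 2568--2597.

\bibitem{DS1} G. Devillanova, S. Solimini, \emph{Concentration estimates and multiple solutions to elliptic problems at critical growth}, Adv. Differential Equations 7 (2002), 1257--1280.

\bibitem{DS2} G. Devillanova, S. Solimini, \emph{A multiplicity result for elliptic equations at critical growth in low dimension}, Commun. Contemp. Math. 5 (2003), 171--177.

\bibitem{FH} E. Fadell, S. Husseini, \emph{Geometry and Topology of Configuration Spaces}, Springer, 2001.

\bibitem{FJ} D. Fortunato, E. Jannelli, \emph{Infinitely many solutions for some nonlinear elliptic problems in symmetrical domains}, Proc. Roy. Soc. Edinburgh Sect. A 105 (1987), 205--213.

\bibitem{FN} R. Fox, L. Neuwirth, \emph{The braid groups}, Math. Scand. 10 (1962), 119--126.

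\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{IP1} A. Iacopetti, F. Pacella, \emph{Asymptotic analysis for radial sign-changing solutions of the Brezis-Nirenberg problem in low dimensions}, Progr. Nonlinear Differential Equations Appl. 86 (2015), 325--343.

\bibitem{IP2} A. Iacopetti, F. Pacella, \emph{A nonexistence result for sign-changing solutions of the Brezis-Nirenberg problem in low dimensions}, J. Differential Equations 258 (2015), 4180--4208.

\bibitem{LVWW} F. Li, G. Vaira, J. Wei, Y. Wu, \emph{On Brezis-Nirenberg problems: open questions and new results in dimension six}, arXiv:2509.19863.

\bibitem{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{PV} A. Pistoia, G. Vaira, \emph{Nodal solutions of the Brezis-Nirenberg problem in dimension 6}, Anal. Theory Appl. 38 (2022), 1--25.

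\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990), 1--52.

\bibitem{SZ} M. Schechter, W. Zou, \emph{On the Br\'ezis-Nirenberg problem}, Arch. Ration. Mech. Anal. 197 (2010), 337--356.

\bibitem{SWY} L. Sun, J. Wei, W. Yang, \emph{On Brezis' first open problem: a complete solution}, arXiv:2503.06904.

\bibitem{SWW} A. Szulkin, T. Weth, M. Willem, \emph{Ground state solutions for a semilinear problem with critical exponent}, Differential Integral Equations 22 (2009), 913--926.

\bibitem{TYZ} H. Tavares, S. You, W. Zou, \emph{Least energy positive solutions of critical Schr\"odinger systems with mixed competition and cooperation terms: the higher dimensional case}, J. Funct. Anal. 283 (2022), 109497.

\bibitem{WY} J. Wei, S. Yan, \emph{Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$}, J. Funct. Anal. 258 (2010), 3048--3081.

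\end{thebibliography}

\end{document}
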